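# Iterated logarithms with bubbling: the Hermitian–Yang–Mills flow on Kähler surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time asymptotics of the Hermitian–Yang–Mills flow on every holomorphic vector bundle over a compact Kähler surface. After rescaling by exponentials, powers of $t$ and powers of iterated logarithms, the metric converges away from finitely many points to a direct sum of Hermitian–Einstein metrics. In general the exponents differ from those of the Haiden–Katzarkov–Kontsevich–Pandit weight filtration, because shrinking instantons change them. The same convergence holds in every dimension when the Harder–Narasimhan–Seshadri graded sheaf is locally free.

## 1. Introduction

Let $E$ be a holomorphic vector bundle on a compact connected Kähler manifold $(X,\omega)$ of dimension $n$. Its slope is $\operatorname{sl}E=\int c_1(E)\omega^{n-1}/\operatorname{rk}E$. The Hermitian–Yang–Mills flow is
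$$h^{-1}\dot h=-\mathcal K(h),\qquad \mathcal K(h)=2i\Lambda F_h-\frac{4\pi n\operatorname{sl}E}{\int\omega^n}.\tag{1.1}$$

### Known results

Daskalopoulos–Wentworth [DW], Jacob [J] and Sibley [Sib] identified the limit of the associated connections. It is the double dual of the graded sheaf of the Harder–Narasimhan–Seshadri (HNS) filtration. The best previous results on the growth of $h(t)$ itself are the following.

- Haiden–Katzarkov–Kontsevich–Pandit [HKKP2] treat $n=1$. Up to $O(1)$, $\log h(t)$ is a combination of $t,\log t,\log\log t,\dots$, given by the Harder–Narasimhan filtration and their iterated weight filtration [HKKP1].
- Lam [L, Theorem 1.1] proves the same statement, again up to $O(1)$, for all $n$, provided that $E$ is semistable and its Jordan–Hölder graded sheaf is locally free.

An extension to singular graded sheaves is anticipated in [HKKP2, §§1, 4.1]. It is stated as an expectation after [L, Theorem 1.1], with the weight filtration taken in the category of coherent sheaves modulo those supported in codimension two.

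### New results

**Theorem 1.** *Assume either that $n=2$ and $E$ is arbitrary, or that $n$ is arbitrary and $E$ has an HNS filtration by subbundles. There is a unique filtration $0=E_0\subsetneq\dots\subsetneq E_l=E$ by saturated subsheaves, with labels*
$$\beta_1<\dots<\beta_l\quad\text{in}\quad \mathbb R\,t\oplus\mathbb Q\log t\oplus\mathbb Q\log\log t\oplus\cdots,$$
*that has the following property.*

*Put $G_j=(E_j/E_{j-1})^{**}$. Let $Z$ be the set where some $E_j/E_{j-1}$ is not locally free; it is finite, and empty in the second case. Identify $E$ with $\bigoplus G_j$ over $X\setminus Z$ by any smooth splitting, and put $\beta=\bigoplus\beta_j\,\mathrm{id}_{G_j}$. For every solution of (1.1) there are Hermitian–Einstein metrics $h_j$ on $G_j$ such that*
$$h(t)\big(e^{-\beta(t)/2}\,\cdot\,,\,e^{-\beta(t)/2}\,\cdot\,\big)\longrightarrow h_1\oplus\dots\oplus h_l$$
*uniformly on compact subsets of $X\setminus Z$.*

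The proof also computes the labels. The coefficient of $t$ in $\beta_j$ is
$$\nu_j=4\pi n(\operatorname{sl}E-\operatorname{sl}G_j)\Big/\int\omega^n.$$
The coefficients of $\log t$ give the admissible filtration of least norm (Definition 3.2) on the double dual of each Harder–Narasimhan quotient. The remaining coefficients come from the finite recursion of §2, applied to the quiver representation of §3.4.

**Corollary 2.** *Let $n=2$, and let the bundle $E$ be a non-split extension*
$$0\to L\to E\to\mathcal I\otimes L'\to0,$$
*where $L,L'$ are line bundles of equal degree and $\mathcal I$ is an ideal sheaf of finite colength. Let $d\ge0$ be the least integer with $\mathfrak m_p^d\subset\mathcal I_p$ for all $p$. Then $E_1=L$ and*
$$\beta_1=-\tfrac{d+1}2\log t,\qquad\beta_2=\tfrac{d+1}2\log t .$$

The weight filtration modulo codimension two predicts $\mp\frac12\log t$ for every $d$. Theorem 1 therefore goes beyond [HKKP2] and [L] in three ways.

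1. It covers all bundles on surfaces, including those for which the flow bubbles. The expected formula for this case turns out to be false, and it fails in every dimension $n\ge2$ (§6).
2. It covers unstable bundles with locally free graded sheaf in every dimension.
3. It replaces the bounded error by convergence, even for curves.

We do not prove a general formula for singular graded sheaves when $n\ge3$.

**Method.** We reduce (1.1) to a flow on a quiver representation. The stable summands of $\bigoplus G_j$ are vertices whose mass is their rank. The points of $Z$ give vertices of *mass zero*, which carry ADHM data.

The recursion and the use of approximate solutions come from [HKKP1, HKKP2]. Describing the first filtration by norm minimisation follows [HKKP1, IN]. The gluing is of Taubes–Donaldson type [DK, Ch. 7]. Treating points as simple constituents alongside stable bundles is familiar from the Uhlenbeck compactification [T].

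### Standard facts and conventions

We use the following results [D85, D87, UY, Sim]. Polystable bundles have Hermitian–Einstein metrics. The flow (1.1) exists for all time, and $\sup|\mathcal K(h(t))|$ is bounded. For two metrics $K$ and $h=Ke^s$,
$$\int_X\operatorname{tr}\big(s(\mathcal K(h)-\mathcal K(K))\big)\ge c\int_X\frac{|\nabla_Ks|^2}{1+|s|},\tag{1.2}$$
$$\Delta\log(\operatorname{tr}e^s+\operatorname{tr}e^{-s})\ge-C\big(|\Lambda F_h|_h+|\Lambda F_K|_K\big).\tag{1.3}$$
Here $\Delta=\operatorname{div}\operatorname{grad}$. Inequality (1.2) is the convexity formula for Donaldson's functional, combined with $(e^w-1)/w\ge1/(1+|w|)$.

Throughout, $t$ is large and $C,c,\delta$ are positive constants independent of $t$. The exponent $\delta$ may decrease from line to line, so it absorbs powers of $\log t$.

## 2. Quiver flows with massless vertices

### 2.1 The flow

Fix a finite quiver with a Hermitian space $M_i$ and a mass $m_i\in\mathbb Z_{\ge0}$ at each vertex. Write $\bigoplus M_i=M_+\oplus M_\circ$ for the massive and massless parts. Let $\mathfrak g=\bigoplus\operatorname{End}M_i$, and regard $m$ as a central element of $\mathfrak g$.

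Invertible elements of $\mathfrak g$ act on the space $\mathcal R$ of representations by $g\cdot\phi=g\phi g^{-1}$. The moment map is defined by $\operatorname{tr}(\mu(\phi)\xi)=\langle[\xi,\phi],\phi\rangle$.

Let $\Gamma=\prod_{m_i=0}GL(M_i)$. Call $\psi\in\mathcal R$ *minimal* if $\mu(\psi)$ vanishes on $M_\circ$. By Kempf–Ness theory [KN, Sch], the minimal vectors in $\overline{\Gamma\cdot\phi}$ are its vectors of least norm. They form a single orbit $\mathcal M(\phi)$ of the unitary subgroup of $\Gamma$, and this orbit depends continuously on $\phi$. Let $\bar\mu(\phi)$ be the value of $\mu$ on $\mathcal M(\phi)$.

**Lemma 2.1.** *There are $C,\delta_0>0$ with the following properties.*

*(a) $\operatorname{dist}(\mathcal M(\phi),\mathcal M(\phi'))\le C|\phi-\phi'|^{\delta_0}(|\phi|+|\phi'|)^{1-\delta_0}$.*

*(b) For every $\phi$ and $0<\epsilon<\frac12$ there is $u\in\Gamma$ with $\|u^{\pm1}\|\le\epsilon^{-C}$ and $\operatorname{dist}(u\cdot\phi,\mathcal M(\phi))\le\epsilon|\phi|$.*

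*Proof.* The left side of (a) is continuous, semialgebraic, homogeneous of degree one, and zero on the diagonal. Apply the Łojasiewicz inequality [BCR, §2.6].

For (b), take $|\phi|=1$ and consider the infimum of $\|u\|+\|u^{-1}\|$ subject to $\operatorname{dist}(u\cdot\phi,\mathcal M(\phi))<\epsilon$. By continuity of $\mathcal M$, it is locally bounded in $\phi$. Its supremum over the unit sphere is thus a finite, monotone, semialgebraic function of $\epsilon$. Such a function is bounded by a power of $1/\epsilon$. ∎

Let $\theta\in\mathfrak g$ be central, rational and zero on $M_\circ$. Consider the metrics $k=g^*g$ on $M_+$ for which the $M_i$ are orthogonal. Give the tangent vector $g^*sg$ the squared norm $|s|_m^2=\operatorname{tr}(ms^2)$. This is a complete symmetric space of nonpositive curvature. On it define
$$f(k)=\inf_{u\in\Gamma}|ug\cdot\phi|^2+\operatorname{tr}(\theta\log k).$$

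For self-adjoint $s=s_++s_\circ\in\mathfrak g$, decompose $\psi=\sum\psi_w$ into eigenvectors of $[s,\cdot]$. Then
$$|e^{s/2}\cdot\psi|^2=|\psi|^2+\operatorname{tr}(\mu(\psi)s)+Q(s,\psi),\qquad Q(s,\psi)=\sum_w(e^w-1-w)|\psi_w|^2.\tag{2.1}$$
Taking $\psi\in\mathcal M(g\cdot\phi)$ gives
$$f(g^*e^{s_+}g)=f(k)+\operatorname{tr}\big((\bar\mu(g\cdot\phi)+\theta)s_+\big)+\inf_{s_\circ}Q(s,\psi).$$
The last term is nonnegative and is $O(|s_+|^2)$ near $s_+=0$. So $f$ is convex and $C^1$. Its gradient flow, which we call the *flow of $(\phi,\theta)$*, is
$$m\,g^{*-1}\dot k\,g^{-1}=-\bar\mu(g\cdot\phi)-\theta.\tag{2.2}$$
By convexity, solutions exist for all positive time, and the distance between two solutions does not increase.

We also need to compare a solution $k$ with an arbitrary $C^1$ path $\tilde k$. At a given time write $\tilde k=g^*g$ and $k=g^*e^{s_+}g$. Choose any $\psi\in\overline{\Gamma g\cdot\phi}$, and choose $s_\circ$ so that $|e^{s/2}\cdot\psi|^2$ is within $\epsilon$ of its infimum over $s_\circ$. Then
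$$\tfrac12\tfrac d{dt}|s_+|_m^2\le\epsilon-\operatorname{tr}(es)-Q(s,\psi),\qquad e:=m\,g^{*-1}\dot{\tilde k}g^{-1}+\mu(\psi)+\theta.\tag{2.3}$$
Indeed, by convexity the motion of $k$ contributes at most $f(\tilde k)-f(k)$ to the left side, and (2.1) bounds this difference. The motion of $\tilde k$ contributes $-\operatorname{tr}(m\,g^{*-1}\dot{\tilde k}g^{-1}s_+)$.

### 2.2 Asymptotics

Let $\beta=r_1\log t+r_2\log\log t+\cdots$ be a finite sum, where the $r_j$ commute and are diagonalisable with rational eigenvalues. A path $k$ has *type $\beta$* if $k(e^{-\beta/2}\cdot,e^{-\beta/2}\cdot)$ converges to a metric on $M_+$ for which all $r_j$ are self-adjoint. Completeness of the space of metrics gives:

> $(*)$ If the paths $k_j$ have type $\beta$ and $\limsup_{t\to\infty}\operatorname{dist}(k(t),k_j(t))\to0$ as $j\to\infty$, then $k$ has type $\beta$.

A representation is *$\theta$-semistable* if $\operatorname{tr}\theta=0$ and $\operatorname{tr}(\theta|_{M'})\le0$ for every subrepresentation $M'$. Semistable representations form an abelian category of finite length. Its simple objects are called stable, and their direct sums polystable. By King's theorem [K], a polystable representation is conjugate to a solution of $\mu+\theta=0$.

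A vector $\phi$ has *weight* $w$ for $r\in\mathfrak g$ if $[r,\phi]=w\phi$. Suppose that $r$ is self-adjoint with rational eigenvalues and that $\phi$ has weight $-1$. Split each vertex into the eigenspaces of $r$. Then $\phi$ becomes a representation of the resulting quiver, and we give it the parameter $\theta=mr$. We call this the *graded system*. The pair $(\phi,r)$ is *balanced* if its graded system is semistable.

**Proposition 2.2.**

*(A) If $\phi$ is $\theta$-semistable, all solutions of the flow of $(\phi,\theta)$ have a common type.*

*(B) If $(\phi,r)$ is balanced, all solutions of the flow of $(\phi,0)$ have type $r\log t+\beta'(\log t)$, where $\beta'$ is the type of the graded system.*

*Proof.* **Step 1: (A) for the graded system implies (B).** Let $x(\tau)$ solve the graded system, and put $\tau=\log t$ and $v=x^{-1/2}x'x^{-1/2}$. The moment map of a vector of pure weight commutes with $r$. So a vector that is minimal for the graded quiver is minimal for the original one. Since $t^{r/2}\cdot\phi=t^{-1/2}\phi$, the path $\tilde k=t^rx(\tau)$ solves the flow of $(\phi,0)$. It has the stated type.

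For $\psi\in\mathcal M(\tilde k^{1/2}\cdot\phi)$ we have $\mu(\psi)=-m(r+v)/t$. The energy identity for $x$ reads
$$t|\psi|^2+\int^\tau|v|_m^2=\text{const}-\operatorname{tr}(mr\log x)=O(\log\tau).\tag{2.4}$$

Now let $k$ be any solution, and use (2.3) with $e=0$. The endomorphism $s_+$ is bounded. Put $u=e^{i\vartheta s}$ with $\vartheta>0$ small and fixed. For every $s_\circ$,
$$c\,|[s_+,\mu(\psi)]|\le|\mu(u\cdot\psi)-\mu(\psi)|\le C|\psi|\,|u\cdot\psi-\psi|\le C|\psi|\,Q(s,\psi)^{1/2}.$$
Hence $|[s_+,r+v]|^2\le-C\log\tau\,\frac d{d\tau}|s_+|_m^2$. With (2.4), this gives $\int^\tau|[s_+,r]|^2=O(\log\tau)$.

So $[s_+,r]\to0$ along a sequence $t_j\to\infty$, and $k(t_j)$ is at distance $o(1)$ from a metric commuting with $r$. The solution through that metric has the form $t^rx_j(\log t)$, and it remains at distance $o(1)$ from $k$. Now $(*)$ proves (B).

We prove (A) by induction on the length $\ell$ of $\phi$ in the semistable category.

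**Step 2: the next grading.** Call a real-diagonalisable $r\in\mathfrak g$ *allowed* if $\phi=\phi_0+(\text{terms of weight}\le-1)$, where $\phi_0$ has weight $0$ and is polystable. A split Jordan–Hölder filtration with labels $1,\dots,\ell$ gives an allowed $r$.

Given an allowed $r$, decompose $\phi_0$ into $\ell$ stable summands on which $r$ has eigenvalues $\lambda_a$. The same decomposition is allowed for every $\lambda$ such that $\lambda_b-\lambda_a\ge1$ whenever $a\ne b$ and $\phi$ has a nonzero component from $b$ to $a$. Only finitely many such rational polyhedra and dimension vectors occur. So $\operatorname{tr}(mr^2)$ has a rational minimiser $r$ among the allowed elements. Write $\phi=\phi_0+\phi_1+\phi'$, where $\phi_1$ has weight $-1$ and $\phi'$ has weights $<-1$.

After conjugating, we may assume that $r$ is self-adjoint and $\mu(\phi_0)+\theta=0$. We may also assume that $\phi_0=\bigoplus S_j\otimes M_j'$ orthogonally, with the $S_j$ stable and pairwise non-isomorphic. Conjugating further by $1+\xi$, with $\xi$ of weight $-1$, we arrange $\phi_1\perp[\mathfrak g,\phi_0]$.

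The commutant of $\phi_0$ is $\mathfrak a=\bigoplus\operatorname{End}M'_j$, and it contains $r$. The $\mathfrak a$-bimodule $[\mathfrak g,\phi_0]^\perp$ is the representation space of a quiver with vertex spaces $M'_j$. Give it the masses $m_j'=\operatorname{tr}(m|_{S_j})$.

The pair $(\phi_1,r)$ is balanced. Indeed, adding scalars to $r$ shows that $\operatorname{tr}(mr)=0$. If $\Pi\in\mathfrak a$ is the orthogonal projection onto a graded subrepresentation of $\phi_1$, then $r-\epsilon\Pi$ is allowed for small $\epsilon>0$. Hence $\operatorname{tr}(mr\Pi)\le0$.

If $mr=0$, the massless group contracts $\phi_1$ to zero. The flow of $(\phi_1,0)$ is then constant, and the recursion stops. Otherwise the graded system has total dimension $\ell$ and nonzero parameter. Its stable factors cannot all be one-dimensional, so its length is less than $\ell$. By induction and Step 1, in both cases all solutions for $(\phi_1,0)$ have a common type $\beta=r\log t+O(\log\log t)$.

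**Step 3: the flow of $(\phi,\theta)$ has the same type.** Let $k'$ solve the flow of $(\phi_1,0)$, and let $\tilde k$ be the metric it induces on $M_+$. On the massive vertices $k'=g^*g$, where $g=yt^{r/2}\in\mathfrak a$ and $y^{\pm1}=O(\log^Ct)$. Thus
$$g\cdot\phi_1=O(t^{-1/2}\log^Ct),\qquad g\cdot\phi'=O(t^{-1/2-\delta}).$$
Multiply $g$ by the element given by Lemma 2.1(b) for the new quiver, with $\epsilon=t^{-\delta_1}$ and $\delta_1>0$ sufficiently small. These bounds persist. In addition, the moment map of the new quiver at $g\cdot\phi_1$ now equals its $\bar\mu$ up to $O(t^{-1-\delta})$.

Put $\psi=g\cdot\phi=\phi_0+w$. For self-adjoint $\xi\in\mathfrak g$,
$$\operatorname{tr}((\mu(\psi)+\theta)\xi)=2\operatorname{Re}\langle[\xi,\phi_0],g\cdot\phi'\rangle+\langle[\xi,w],w\rangle .$$
So the error in (2.3) satisfies $|e|\le Ct^{-1/2-\delta}$ and $|Pe|\le Ct^{-1-\delta}$, where $P$ is the orthogonal projection onto $\mathfrak a$.

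Let $k$ solve the flow of $(\phi,\theta)$. By Lemma 2.1(b), we can use (2.3) with $\epsilon=t^{-2}$ and $|s_\circ|\le C(\log t+|s_+|)$. We also have
$$|s-Ps|\le C|[s,\phi_0]|\le C|[s,\psi]|+C|w||s|,\qquad Q(s,\psi)\ge\frac{c\,|[s,\psi]|^2}{1+|s|}.$$
Young's inequality now gives
$$\frac d{dt}|s_+|_m^2+\frac{c\,|[s,\psi]|^2}{1+|s|}\le Ct^{-1-\delta}(1+|s_+|).\tag{2.5}$$
In particular, $s_+$ is bounded.

There are therefore times $t_j\to\infty$ with $\frac d{dt}|s_+|_m^2\ge-1/t_j$. At these times $|s-Ps|\to0$. So $k(t_j)$ is at distance $o(1)$ from a metric induced from the new quiver. Let $k'_j$ be the solution for $(\phi_1,0)$ starting at that metric at time $t_j$.

The paths $k'_j$ stay within a fixed distance of $k'$, so (2.5) holds for them with uniform constants. Integrating it gives $\sup_{t\ge t_j}\operatorname{dist}(k,\tilde k_j)\to0$. By $(*)$, $k$ has type $\beta$. ∎

## 3. The filtration and its quiver

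In the second case of Theorem 1, we consider only filtrations by subbundles and omit everything concerning points of $Z$. In the first case, fix at each $p\in X$ holomorphic coordinates $z$ with $\omega=\omega_0+O(|z|^2)$, where $\omega_0=\frac i2\sum dz_j\wedge d\bar z_j$.

### 3.1 Admissible filtrations

Let a bundle $S$ be filtered by saturated subsheaves $S_j$, with labels $\lambda_1\le\dots\le\lambda_l$. The labels lie in $\mathbb R$, or in the lexicographically ordered group $\mathbb R^2\supset0\times\mathbb R=\mathbb R$. Put $G_j=(S_j/S_{j-1})^{**}$ and $G=\bigoplus G_j$; these are vector bundles. A map $G_j\to G_i$ has *weight* $\lambda_i-\lambda_j$.

Near $p$, trivialise the $G_j$, so that $G=W\otimes\mathcal O$. Over $\mathcal O_p[1/z_a]$, for $a=1,2$, the graded pieces equal the $G_j$ and are free. So the filtration has splittings $\sigma_a:G\to S$ over these rings. The transition matrix $T=\sigma_1^{-1}\sigma_2$ is block unipotent, with entries in $\mathcal O_p[1/z_1z_2]$.

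Call such a matrix *tame* if the coefficient of each Laurent monomial of total degree $d$ has weights $\le d$. Tame matrices form a group, and tameness does not depend on the frames of the $G_j$.

**Lemma 3.1.** *If $T$ is tame, the splittings can be changed so that*
$$T=1-\sum_{i,j\ge0}c_{ij}\,z_1^{-i-1}z_2^{-j-1},\tag{3.1}$$
*where the sum is finite and $c_{ij}\in\operatorname{End}W$ has weights $\le-(i+j+2)$.*

*Proof.* Treat the block superdiagonals in order. Sort the monomials on the current one as $f_1+f_2+f_-$. Here $f_a$ has entries in $\mathcal O_p[1/z_a]$, and $f_-$ consists of the finitely many monomials with both exponents negative. Changing the splittings replaces $T$ by $(1-f_1)T(1-f_2)$. This matrix is tame, has the same earlier superdiagonals, and has $f_-$ on the current one. ∎

**Definition 3.2.** Let $S$ be semistable. A filtration by saturated subsheaves of the same slope as $S$, with real labels, is *admissible* if:

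- **(G)** $(S_j/S_{i-1})^{**}$ is polystable whenever $i\le j$ and $\lambda_j-\lambda_i<1$;
- **(L)** at every point there are splittings with tame transition matrix.

Its squared norm is $\sum\lambda_j^2\operatorname{rk}G_j$.

Condition (G) is the "paracomplemented" condition of [HKKP2]. The additional condition (L) says that $\lambda_j-\lambda_i$ bounds the pole order of the corresponding block of $T$. It is automatic at points where the filtration is by subbundles.

**Lemma 3.3.** *There is an admissible filtration of least norm, with rational and strictly increasing labels.*

*Proof.* A Jordan–Hölder filtration with widely spaced labels is admissible. If $\lambda$ is admissible for a chain, then so is every $\lambda'$ in the rational polyhedron
$$\lambda'_j-\lambda'_i\ge\lfloor\lambda_j-\lambda_i\rfloor\qquad(i<j).$$
Below a given norm, only finitely many such polyhedra and rank vectors occur. So the minimum is attained, at a rational point.

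Now merge steps with equal labels. This preserves (G). The matrix (3.1) has no off-diagonal blocks of weight zero. So $\sigma_1$ and $\sigma_2$ induce the same splitting of each merged quotient. By Hartogs' theorem, this splitting identifies the double dual of that quotient near $p$ with the sum of the corresponding $G_j$. Hence (L) is also preserved. ∎

### 3.2 A normal form for $E$

Apply Lemma 3.3 to the double dual of each Harder–Narasimhan quotient of $E$, and pull the filtrations back to $E$. We obtain a filtration by saturated subsheaves, with polystable $G_j$ and strictly increasing labels $(\nu_j,\lambda_j)\in\mathbb R^2$. Let $Z$ be its singular set. The filtration of Theorem 1 will refine this one by direct summands of the $G_j$, so it has the same $G$ and $Z$.

The splittings in (L) lift to $E$. Their transition matrices are tame, because a block with $\nu_i<\nu_j$ has weight less than every real number.

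Write $G=\bigoplus_FF\otimes M_F$, compatibly with the $G_j$, where $F$ runs over pairwise non-isomorphic stable bundles. Choose Hermitian–Einstein metrics on the $F$, and inner products on the $M_F$ making the $G_j$ orthogonal. Let $h_G$ and $\nabla_G$ be the resulting metric and connection.

The parallel endomorphisms of $G$ form the algebra $\mathfrak a=\bigoplus\operatorname{End}M_F$. The two components of the labels define self-adjoint elements $\nu,r\in\mathfrak a$, with $\nu$ central. We have $\mathcal K(h_G)=-\nu$, where $\mathcal K$ always uses the constant in (1.1).

Near $p\in Z$, use holomorphic frames of the $F$ in which $h_G=1+O(|z|^2)$. Then $\mathfrak a$ acts by constant matrices. Take $\sigma_1,\sigma_2$ as in Lemma 3.1.

Fix a partition of unity $\eta_1+\eta_2=1$ on $\mathbb C^2\setminus0$ that depends only on $|z_1|/|z|$, with $\eta_a=0$ near $\{z_a=0\}$. Identify $E$ with $G$ over $X\setminus Z$ by a smooth splitting equal to $\eta_1\sigma_1+\eta_2\sigma_2$ near each $p\in Z$. Then $\bar\partial_E=\bar\partial_G+a$, where $a$ has negative weights. Near $p$,
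$$a=(\eta_1+\eta_2T)^{-1}(T-1)\,\bar\partial\eta_2,\tag{3.2}$$
which has weights $\le-2$.

**Lemma 3.4.** *There is an automorphism $\gamma=1+(\text{terms of negative weight})$ of $G$, smooth on all of $X$, such that*
$$a^\gamma:=\gamma a\gamma^{-1}-(\bar\partial_G\gamma)\gamma^{-1}=\alpha+(\text{terms of weight}<-1),$$
*where $\alpha$ is a harmonic $(0,1)$-form on $X$ of weight $-1$.*

*Proof.* For any such $\gamma$, the components of $a^\gamma$ of weight $>-2$ are smooth on $X$, by (3.2). Suppose that $a^\gamma$ has weights $\le-d$, where $0<d\le1$. By integrability, its part of weight $-d$ is $\bar\partial_G$-closed.

If $d<1$, consider a block $G_j\to G_i$ of this weight. By Hartogs' theorem, the double dual of the subquotient with steps $i,\dots,j$ is the direct sum of the intermediate pieces and the extension defined by this block. It is polystable by (G), so the extension splits. Thus the part of weight $-d$ equals $\bar\partial_Gu$ for a smooth $u$ of weight $-d$. Replacing $\gamma$ by $(1+u)\gamma$ removes it.

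After finitely many steps we reach $d=1$. There the same operation removes the exact part and leaves the harmonic part. ∎

### 3.3 ADHM data

An *ADHM datum* $D=(B_1,B_2,I,J)$ consists of $B_a\in\operatorname{End}V$, $I:W\to V$ and $J:V\to W$, with $[B_1,B_2]+IJ=0$. It defines a complex $V\xrightarrow{\iota_z}V\oplus V\oplus W\xrightarrow{\varpi_z}V$, where
$$\iota_z=(z_1-B_1,\ z_2-B_2,\ J)^{\mathsf T},\qquad\varpi_z=(B_2-z_2,\ z_1-B_1,\ I).$$
The datum is *regular* if no proper $B$-invariant subspace contains $\operatorname{im}I$ and no nonzero one lies in $\ker J$.

We use the ADHM construction in the following form ([D84], [DK, §3.3]). For regular $D$, the cohomology of the complex is a holomorphic bundle $\mathcal E$ on $\mathbb C^2$. For each inner product on $W$ there is a unique inner product on $V$, depending smoothly on it, that makes $D$ minimal for $GL(V)$. The induced *instanton metric* on $\mathcal E$ satisfies $\Lambda_{\omega_0}F=0$ and $\int|F|^2=8\pi^2\dim V$.

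**Lemma 3.5.** *For each $p\in Z$ there are a finite-dimensional $\mathbb R^2$-graded space $V$ and an ADHM datum $D$ of weights $\le-1$ such that $JB_1^iB_2^jI=c_{ij}$.*

*Proof.* Start with $W[x_1,x_2]$, and give $x_1^ix_2^jw$ the label of $w$ minus $(i+j+1)$. Set
$$Iw=w,\qquad J(x_1^ix_2^jw)=c_{ij}w,\qquad B_1v=x_1v.$$
Define $B_2$ recursively by
$$B_2(x_2^jw)=x_2^{j+1}w,\qquad B_2(x_1v)=x_1B_2v+IJv.$$
The ADHM equation and the formula for $c_{ij}$ hold by construction. The weight bounds follow from Lemma 3.1, using induction for $B_2$.

Only finitely many $c_{ij}$ are nonzero. So for large $N$, the four maps also lower the real grading $N\nu+\lambda$. The homogeneous vectors whose real degree is below all degrees in $W$ span a $B$-invariant subspace of $\ker J$, of finite codimension. Let $V$ be the quotient by this subspace. ∎

Divide $V$ by the largest $B$-invariant subspace of $\ker J$. This gives a regular datum $\bar D$ on a space $\bar V$, with the same $c_{ij}$. All sufficiently long words in $B_1,B_2$ vanish, so $\bar D\oplus0$ lies in the closure of $GL(V)\cdot D$.

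Put $R_a=(z_a-B_a)^{-1}$. Over $\{z_1\neq0\}$ and $\{z_2\ne0\}$, the bundle $\mathcal E$ of $\bar D$ has the frames
$$w\mapsto(0,-R_1Iw,w),\qquad w\mapsto(R_2Iw,0,w).$$
Subtracting $\iota_z(R_1R_2Iw)$ from the second shows that the transition matrix is $1-JR_1R_2I=T$. By Hartogs' theorem, $\mathcal E\cong E$ near $p$, and these frames correspond to $\sigma_1,\sigma_2$.

For any quadruple $D$ on Hermitian spaces with $|D|/|z|$ small, let $a(D)$ be the form (3.2) with $T=1-JR_1R_2I$. Let $1+b(D)$ be the Hermitian form on $W$ given by the squared distance from $(\eta_2R_2Iw,-\eta_1R_1Iw,w)$ to $\operatorname{im}\iota_z$. For regular minimal data, these describe the holomorphic structure and the instanton metric in our splitting.

Both are smooth in $(D,z)$ and invariant under simultaneous positive scaling of $D$ and $z$. Put $\kappa=(\eta_2-|z_2|^2/|z|^2)/(z_1z_2)$. To first order in $D$, $\iota_z^*$ sends the vector above to $|z|^2\kappa Iw+J^*w$. Also,
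$$\eta_1^2/|z_1|^2+\eta_2^2/|z_2|^2=|z|^2|\kappa|^2+|z|^{-2}.$$
Therefore
$$\begin{aligned}
a(D)&=-\frac{JI}{z_1z_2}\,\bar\partial\eta_2+O(|D|^3|z|^{-4}),\\
b(D)&=\frac{I^*I-JJ^*}{|z|^2}-\kappa JI-(\kappa JI)^*+O(|D|^3|z|^{-3}).
\end{aligned}\tag{3.3}$$
These expansions may be differentiated in $D$ and $z$.

### 3.4 The quiver of $E$

Take a vertex of mass $\operatorname{rk}F$, with space $M_F$, for each $F$. Take a vertex of mass zero for each eigenspace of $\nu$ in each $V_p$, $p\in Z$.

Let $\mathcal R$ consist of a harmonic $\operatorname{End}G$-valued $(0,1)$-form $\alpha$ together with quadruples $(B_1,B_2,I,J)_p$, all commuting with $\nu$. Give it the squared norm
$$\frac1{\operatorname{Vol}X}\Big(2\|\alpha\|_{L^2}^2+4\pi^2\sum_p\big(|B_1|^2+|B_2|^2+|I|^2+|J|^2\big)\Big).\tag{3.4}$$
Choose suitably normalised bases of the fibres $F_p$ and of the harmonic spaces $\mathcal H^{0,1}(\operatorname{Hom}(F,F'))$. Then $\mathcal R$ is the representation space of a quiver. Let $\phi\in\mathcal R$ consist of the form $\alpha$ of Lemma 3.4 and the weight $-1$ parts $D_p^1$ of the data of Lemma 3.5.

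**Lemma 3.6.** *The pair $(\phi,r)$ is balanced.*

*Proof.* Shifting all labels preserves admissibility, so $\operatorname{tr}(mr)=0$.

Let $\Pi$ be the orthogonal projection onto a graded subrepresentation. For small $\epsilon>0$, the form $a^\gamma$ and the data $D_p$ still have weights $\le-1$ for the grading $(\nu,r-\epsilon\Pi)$. This grading refines the filtration of each Harder–Narasimhan quotient.

The refinement satisfies (G), because off $Z$ the relevant subquotients are direct summands of $G$ of a single slope. It satisfies (L), because $c_{ij}=JB_1^iB_2^jI$ has weights $\le-(i+j+2)$. Minimality gives $\operatorname{tr}m(r-\epsilon\Pi)^2\ge\operatorname{tr}mr^2$. Hence $\operatorname{tr}(mr\Pi)\le0$. ∎

From now on, minimality is used only through this lemma.

## 4. An approximate solution

Let $k(t)$ solve the flow of $(\phi,0)$. Solving $\dot g=\frac12g(\nu+k^{-1}\dot k)$, we obtain $g(t)\in\mathfrak a$ with $g^*g=e^{\nu t}k$. The element $\zeta=\dot gg^{-1}$ is self-adjoint, and
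$$m(2\zeta-\nu)=-\bar\mu(g\cdot\phi).\tag{4.1}$$
By Proposition 2.2(B), $g=y\,e^{\nu t/2}t^{r/2}$ with $y^{\pm1}=O(\log^Ct)$. Extend $g$ to the $V_p$ by taking $y=1$ there.

Put $\rho=t^{-1/2}\log^Nt$, with $N$ large. Conjugation by $g$ turns a fixed tensor into one of size
$$\begin{cases}O(t^{-\delta})&\text{if its weights are}<0,\\ o(\rho)&\text{if its weights are}\le-1,\\ O(t^{-1/2-\delta})&\text{if its weights are}<-1.\end{cases}\tag{4.2}$$
In particular, $2\zeta=\nu+O(\rho^2)$.

We call the identification $g(t)\gamma:E|_{X\setminus Z}\to G$ the *moving gauge*. Extend $|z|$ to a positive continuous function on $X\setminus Z$. Put $\Omega_t=\{|z|\ge t^{-1/4}\}$ and $\Omega_t'=\{|z|\ge\frac12t^{-1/4}\}$. If $Z=\emptyset$, both equal $X$.

**Proposition 4.1.** *There are smooth metrics $K(t)$ on $E$, of class $C^1$ in $t$, that equal $H=(g\gamma)^*h_G$ where $|z|\ge2t^{-1/5}$ and have the following properties. Put $e=K^{-1}\dot K+\mathcal K(K)$.*

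1. *$K^{-1}\dot K$ is uniformly bounded. On $\Omega'_t$, in the moving gauge, $K=h_G(1+O(t^{-\delta}))$ and $\nabla_K=\nabla_G+A$, with $\|A\|_{L^2(\Omega_t')}\le C\rho$.*
2. *$\|e\|_{L^2(X)}\le Ct^{-1/2-\delta}$. Moreover $\sup_Y|e|\le C_Yt^{-1/2-\delta}$ for each compact $Y\subset X\setminus Z$.*
3. *In the moving gauge, $\big|\int_{\Omega_t}\operatorname{tr}(e\xi)\big|\le Ct^{-1-\delta}|\xi|$ for all $\xi\in\mathfrak a$.*

*The estimates are uniform over all solutions $k$, on intervals $[t_0,\infty)$, that stay within a given distance of a fixed solution.*

*Proof.* The constants below depend on $k$ only through the bound on $y^{\pm1}$. This gives the last assertion.

**Step 1: the instantons.** Fix $p\in Z$ and put $\hat g=g\gamma(p)$. Near $p$, we call the identification by $\hat g$ the *local gauge*. Let $H_p$ be the instanton metric for the inner product $\hat g^*\hat g$ on $W$. Let $D_t$ be a minimal datum in $GL(\bar V)\hat g\cdot\bar D$.

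By (4.2), $\hat g\cdot D_p=g\cdot D_p^1+O(t^{-1/2-\delta})$. Lemma 2.1(a) for the group $GL(V_p)$ gives
$$\operatorname{dist}\big(D_t\oplus0,\ \mathcal M(g\cdot D^1_p)\big)\le Ct^{-1/2-\delta},\qquad|D_t|=o(\rho).\tag{4.3}$$
Since $D_p^1$ commutes with $\nu$, minimising it over $GL(V_p)$ or over the subgroup commuting with $\nu$ gives the same moment map.

Choose the unitary frames of $\bar V$ so that $\dot D_t=[\zeta,D_t]+[\zeta_V,D_t]$, with $\zeta_V\in\operatorname{End}\bar V$ self-adjoint. Differentiating the minimality equation gives $\operatorname{Re}\langle\dot D_t,[\zeta_V,D_t]\rangle=0$. Hence $|\dot D_t|\le|[\zeta,D_t]|\le C\rho$.

In the local gauge, on $|z|\ge\rho$, we have $\bar\partial_E=\bar\partial+a_1$ and $H_p=1+b_1$, where $a_1=a(D_t)$ and $b_1=b(D_t)$. By (3.3),
$$|z||\nabla^ja_1|+|\nabla^jb_1|\le C_j\rho^2|z|^{-2-j},\qquad|\dot b_1|\le C\rho^2|z|^{-2}.\tag{4.4}$$

For two instanton metrics on $\mathcal E$, the function $\log(\operatorname{tr}e^s+\operatorname{tr}e^{-s})$ is subharmonic on $\mathbb C^2$, by (1.3). It is therefore at most its limit at infinity, which is the same expression for the two inner products on $W$. Applying this at nearby times gives
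$$|H_p^{-1}\dot H_p|\le|2\zeta|\le C\quad\text{on }\mathbb C^2.\tag{4.5}$$

**Step 2: the outer metric.** The local and moving gauges differ by $\hat\gamma=g\gamma\gamma(p)^{-1}g^{-1}$. We have $\hat\gamma(p)=1$ and $\hat\gamma=1+O(t^{-\delta})$ in every $C^j$ norm. The commutator $[\nu,\hat\gamma]$ is exponentially small. In the local gauge $H=1+b_2$, where
$$|b_2|+|z||\nabla b_2|+|z|^2|\nabla^2b_2|\le C(|z|^2+t^{-\delta}|z|),\qquad|\dot b_2|\le C.\tag{4.6}$$

The form $\alpha_t=g\alpha g^{-1}$ is harmonic and $O(\rho)$. Since $a$ has weights $\le-2$ near $p$, Lemma 3.4 and (4.2) give
$$-(\bar\partial\hat\gamma)\hat\gamma^{-1}=\alpha_t+O(t^{-1/2-\delta})\quad\text{in }C^1.$$
Harmonicity gives $\Lambda\partial_G\alpha_t=0$. So for the *trivial* holomorphic structure near $p$,
$$\mathcal K(\bar\partial,1+b_2)=-\nu+O(t^{-1/2-\delta}).\tag{4.7}$$

In the moving gauge, $H=h_G$ and $\bar\partial_E=\bar\partial_G+a_t$, where
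$$a_t=\alpha_t+\hat\gamma a_1\hat\gamma^{-1}+O_{C^1}(t^{-1/2-\delta}).\tag{4.8}$$
Outside fixed neighbourhoods of $Z$, the same formula holds without the middle term.

**Step 3: gluing.** Let $\rho_1=t^{-1/5}$. Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $K=H_p$ on $|z|\le\rho$ and $K=H$ on $|z|\ge2\rho_1$. On the neck between them, set in the local gauge
$$K=1+\tilde b_1+\tilde b_2,\qquad\tilde b_1=\chi(|z|/\rho_1)\,b_1,\qquad\tilde b_2=(1-\chi(|z|/\rho))\,b_2.$$

By (4.4) and (4.6), $K-H$ and its time derivative are $O(\rho^2|z|^{-2})$ on the neck. So in the moving gauge,
$$K^{-1}\dot K=2\zeta+O\big(\rho^2|z|^{-2}\mathbf 1_{|z|\le2\rho_1}\big)\quad\text{on }|z|\ge\rho.\tag{4.9}$$

On $\Omega_t'$, in the moving gauge, $K=h_G(1+b_3)$. The term $b_3=h_G^{-1}\hat\gamma^{*-1}\tilde b_1\hat\gamma^{-1}$ obeys the spatial bounds for $b_1$ in (4.4). The Chern connection is given by
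$$A=a_t-(1+b_3)^{-1}a_t^*(1+b_3)+(1+b_3)^{-1}\partial_Gb_3.\tag{4.10}$$
Hence $|A-(\alpha_t-\alpha_t^*)|\le C(t^{-1/2-\delta}+\rho^2|z|^{-3})$, and so
$$\|A-(\alpha_t-\alpha_t^*)\|_{L^2(\Omega_t')}\le Ct^{-1/2-\delta}.\tag{4.11}$$
Together with (4.5) and (4.9), this proves (1).

**Step 4: the size of the error.** On $|z|\le\rho$ we have $|\Lambda F_K|\le C|z|^2|F_K|$, and $\|F_K\|_{L^2}$ is bounded. With (4.5), this shows that $e$ has $L^2$ norm $O(\rho^2)$ on this ball. No pointwise curvature bound is needed, so the instanton is allowed to degenerate further.

On $|z|\ge2\rho_1$, (4.8) and harmonicity give $e=O(t^{-1/2-\delta}+\rho^2|z|^{-4})$.

On the neck, let $F(a,b)$ denote the curvature of $(\bar\partial+a,1+b)$. It is a smooth function of the jets of $a$ and $b$, and it vanishes at zero. Any such function $\Phi$ satisfies
$$\Phi(x+x')-\Phi(x)-\Phi(x')=O(|x||x'|).$$
Apply this on each dyadic annulus, rescaled to unit size. By (4.4) and (4.6),
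$$F(a_1,\tilde b_1+\tilde b_2)=F(a_1,\tilde b_1)+F(0,\tilde b_2)+O(t^{-\delta}\rho^2|z|^{-3}).$$

For $|z|\le\rho_1$, the first term is the instanton curvature, so its contraction with $\omega$ is $O(\rho^2|z|^{-2})$. For $|z|\ge\rho_1$, it is $O(\rho^2|z|^{-4})$. The contraction of the second term is given by (4.7) for $|z|\ge2\rho$, and it is $O(t^{-\delta}/\rho)$ for $|z|\le2\rho$. Adding (4.9), we obtain on all of $\{|z|\ge\rho\}$
$$|e|\le C\big(t^{-1/2-\delta}+t^{-\delta}\rho^2|z|^{-3}+\rho^2|z|^{-4}\mathbf 1_{|z|\ge\rho_1}\big).$$
The right side has $L^2$ norm at most $C(t^{-1/2-\delta}+t^{-\delta}\rho+\rho^2\rho_1^{-2})$. Since $\rho^2\rho_1^{-2}=t^{-3/5}\log^{2N}t$, this proves (2).

**Step 5: the parallel part of the error.** On $\Omega_t$,
$$\mathcal K(K)+\nu=2i\Lambda(d_GA+A\wedge A).$$
By (4.11), the quadratic term contributes
$$\int_{\Omega_t}\operatorname{tr}\big(\xi\,2i\Lambda(A\wedge A)\big)=2\langle[\xi,\alpha_t],\alpha_t\rangle_{L^2}+O(t^{-1-\delta}|\xi|).$$

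Since $\xi$ is parallel, Stokes' theorem turns the linear term into
$$-2\sum_{p\in Z}\int_{|z|=t^{-1/4}}\operatorname{tr}(\xi\,iA)\wedge\omega.$$
These spheres have volume $O(t^{-3/4})$. On them, (4.8) and (4.10) give
$$A=a_1-a_1^*+\partial b_1+O(t^{-1/2}\log^Ct).$$
The remainders in (3.3) contribute errors of the same size. So, up to $O(t^{-1-\delta}|\xi|)$, we may use only the quadratic terms of (3.3) and replace $\omega$ by $\omega_0$.

The coefficients of $JI$ and $(JI)^*$ transform by nontrivial characters of the torus rotating $z_1$ and $z_2$. They therefore integrate to zero. For the remaining term, on any sphere centred at $0$,
$$\int i\partial(|z|^{-2})\wedge\omega_0=2\pi^2.$$
Writing $I_t,J_t$ for the components of $D_t$, we conclude that
$$\int_{\Omega_t}\operatorname{tr}\big(\xi(\mathcal K(K)+\nu)\big)=2\langle[\xi,\alpha_t],\alpha_t\rangle_{L^2}+4\pi^2\sum_p\operatorname{tr}\big(\xi(J_tJ_t^*-I_t^*I_t)\big)+O(t^{-1-\delta}|\xi|).$$
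By (3.4) and (4.3), the right side equals
$$\operatorname{Vol}X\cdot\operatorname{tr}_{M_+}\big(\xi\bar\mu(g\cdot\phi)\big)+O(t^{-1-\delta}|\xi|).$$

On the other hand, (4.9) gives
$$\int_{\Omega_t}\operatorname{tr}\big(\xi(K^{-1}\dot K-\nu)\big)=\operatorname{Vol}X\cdot\operatorname{tr}_{M_+}\big(\xi m(2\zeta-\nu)\big)+O(\rho^2\rho_1^2|\xi|).$$
The two main terms cancel by (4.1). This proves (3). ∎

## 5. Proof of Theorem 1

Let $h$ solve (1.1), and write $h=Ke^s$. Put
$$\mathcal N=1+\|s\|_{L^2},\qquad\mathcal Q=\int_X\frac{|\nabla_Ks|^2}{1+|s|}.$$
Pointwise, $\frac12\partial_t\operatorname{tr}s^2=\operatorname{tr}\big(s(h^{-1}\dot h-K^{-1}\dot K)\big)$. So (1.2) gives
$$\tfrac12\tfrac d{dt}\|s\|_{L^2}^2+c\,\mathcal Q\le\Big|\int_X\operatorname{tr}(es)\Big|.\tag{5.1}$$

**Step 1: bounded distance.** The function $|\Lambda F_h|$ is bounded. By Proposition 4.1, $|\Lambda F_K|$ is bounded in $L^2(X)$, and uniformly bounded on compact subsets of $X\setminus Z$. Apply Green's formula to (1.3). In real dimension four, the Green operator maps $L^2$ to every $L^q$ with $q<\infty$. Therefore
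$$\|s\|_{L^q}\le C_q\mathcal N\quad(q<\infty),\qquad\sup_Y|s|\le C_Y\mathcal N\quad(Y\subset X\setminus Z\text{ compact}).\tag{5.2}$$
When $Z=\emptyset$, these bounds hold in any dimension, with $Y=X$.

Work in the moving gauge. Let $\chi_t$ be a cutoff equal to $1$ on $\Omega_t$ and supported in $\Omega'_t$, with $|d\chi_t|\le Ct^{1/4}$. Let $\xi\in\mathfrak a$ be the $L^2$ projection of $\chi_ts$, so that $|\xi|\le C\mathcal N$. The set $X\setminus\Omega_t$ has volume $O(1/t)$. Hölder's inequality and (5.2) give
$$\begin{aligned}\|\nabla_G(\chi_ts)\|_{L^{4/3}}&\le C\big(\|\nabla_Ks\|_{L^{4/3}}+\|A\|_{L^2(\Omega_t')}\|s\|_{L^4}+\|s\,d\chi_t\|_{L^{4/3}}\big)\\&\le C(\mathcal Q\mathcal N)^{1/2}+C_q\,t^{-1/2+1/q}\mathcal N.\end{aligned}\tag{5.3}$$
By the Poincaré inequality, this bounds $\chi_ts-\xi$ in $W^{1,4/3}$. For $n=2$, that space embeds in $L^2$. For $Z=\emptyset$, we can instead use the uniform bound on $e$. In both cases Proposition 4.1(2) gives
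$$\Big|\int_{\Omega_t}\operatorname{tr}\big(e(s-\xi)\big)\Big|\le C_q\,t^{-1/2-\delta}\big((\mathcal Q\mathcal N)^{1/2}+t^{-1/2+1/q}\mathcal N\big).$$
By Proposition 4.1 and (5.2), the other two parts of $\int\operatorname{tr}(es)$ satisfy
$$\Big|\int_{\Omega_t}\operatorname{tr}(e\xi)\Big|\le Ct^{-1-\delta}\mathcal N,\qquad\Big|\int_{X\setminus\Omega_t}\operatorname{tr}(es)\Big|\le C_q\,t^{-1-\delta+1/q}\mathcal N.$$
Take $q$ large, and apply Young's inequality in (5.1). We obtain
$$\tfrac d{dt}\|s\|_{L^2}^2+c\,\mathcal Q\le Ct^{-1-\delta}(1+\|s\|_{L^2}).\tag{5.4}$$
So $\mathcal N$ is bounded and $\int^\infty\mathcal Q\,dt<\infty$.

**Step 2: restarting the quiver flow.** Choose $t_j\to\infty$ with $\mathcal Q(t_j)\to0$. By (5.3), $\chi_ts-\xi\to0$ in $L^{4/3}$ at these times. Since $s$ is $K$-self-adjoint and $K=h_G(1+o(1))$ on $\Omega_t'$, we may replace $\xi$ by its self-adjoint part.

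Let $k_j$ solve the flow of $(\phi,0)$ on $[t_j,\infty)$, with $e^{\nu t_j}k_j(t_j)=(g^*e^\xi g)(t_j)$. These solutions stay within a fixed distance of $k$. Let $K_j$ be the corresponding metrics from Proposition 4.1, and write $h=K_je^{s_j}$.

At time $t_j$ we have $K_j=Ke^\xi$ on $\{|z|\ge2\rho_1\}$. With (5.2), this gives $s_j(t_j)\to0$ in $L^2(Y)$ for each compact $Y\subset X\setminus Z$.

The metrics $K_j$ and $K$ are uniformly equivalent on all of $X$. This is clear on $|z|\ge\rho$. On $|z|\le\rho$ it follows from the maximum principle used for (4.5). Thus $|s_j|\le|s|+C$, which is bounded in $L^4(X)$. It follows that $\|s_j(t_j)\|_{L^2(X)}\to0$.

Inequality (5.4) holds for $s_j$ with constants independent of $j$. Hence $\sup_{t\ge t_j}\|s_j\|_{L^2}\to0$.

Now put $u_j=\log\big((\operatorname{tr}e^{s_j}+\operatorname{tr}e^{-s_j})/(2\operatorname{rk}E)\big)$. Then $0\le u_j\le|s_j|$, and $\Delta u_j\ge-C$ near $Y$ by (1.3). For small $\epsilon>0$, the mean value inequality gives
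$$\sup_Yu_j\le C(\epsilon^{-2n}\|u_j\|_{L^1}+\epsilon^2).$$
Therefore
$$\sup_{t\ge t_j}\ \sup_Y|s_j|\longrightarrow0\qquad(j\to\infty).\tag{5.5}$$

**Step 3: conclusion.** Put $\beta=\nu t+r\log t+\beta'(\log t)$, with $\beta'$ given by Proposition 2.2(B). The joint eigenspaces of its coefficients split each graded piece of §3.2 into holomorphic direct summands. Order these summands by their labels and take preimages in $E$. This gives the filtration of the theorem.

Since $\gamma-1$ has negative weights, $e^{\beta/2}\gamma e^{-\beta/2}\to1$. By Proposition 2.2(B), $K_j(e^{-\beta/2}\cdot,e^{-\beta/2}\cdot)$ therefore converges on $Y$ to $h_G(k_j^\infty\cdot,\cdot)$, for some positive $k_j^\infty\in\mathfrak a$. The eigenspaces of $\beta$ are orthogonal for this metric.

By (5.5), the $k_j^\infty$ form a Cauchy sequence of metrics. Call its limit $k^\infty$. Then $h(e^{-\beta/2}\cdot,e^{-\beta/2}\cdot)$ converges uniformly on $Y$ to $h_G(k^\infty\cdot,\cdot)$. As $k^\infty$ is parallel, this is an orthogonal sum of Hermitian–Einstein metrics.

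Two smooth splittings differ by a unipotent $u$, and $e^{\beta/2}ue^{-\beta/2}\to1$. So the choice of splitting does not matter.

Finally, let $v\ne0$ lie in a fibre over $X\setminus Z$. Then $\log|v|^2_{h(t)}=\beta_j+O(1)$ exactly when $v\in E_j\setminus E_{j-1}$. This determines the labels and the saturated subsheaves $E_j$, which proves uniqueness. In particular, the result does not depend on the choices made in §§2–3. ∎

## 6. The effect of bubbling

In the cases treated by [HKKP2] and [L], uniqueness shows that our filtration agrees with theirs. We now compute cases in which it differs from the weight filtration.

**Proof of Corollary 2.** The bundle $E$ is semistable. Any saturated line subsheaf of the same slope, other than $L$, would map isomorphically onto $L'$ and split the extension. So $E$ is not polystable, and the only chain that can be admissible is $L\subset E$. Condition (G) says that $\lambda_2-\lambda_1\ge1$.

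At a point $p$, the matrix $T$ has a single off-diagonal entry $T_{12}$. A germ $f\in\mathcal O_p$ lies in $\mathcal I_p$ exactly when it lifts to $E_p=E_p[1/z_1]\cap E_p[1/z_2]$. This happens exactly when
$$fT_{12}\in\mathcal O_p[1/z_1]+\mathcal O_p[1/z_2].$$
In the normal form (3.1), it follows that $\mathfrak m_p^{d'}\subset\mathcal I_p$ if and only if $c_{ij}=0$ for all $i+j\ge d'$. Hence (G) and (L) together say that $\lambda_2-\lambda_1\ge d+1$. The labels of least norm are $\mp(d+1)/2$.

The graded system has two one-dimensional massive vertices, with opposite nonzero parameters. They must lie in the same stable factor. The next grading in Proposition 2.2 is therefore constant on $M_+$. It vanishes there because $\operatorname{tr}(mr)=0$, so the recursion stops. ∎

**Counterexamples in every dimension $n\ge2$.** On $\mathbb P^2$ we have $H^2(\mathcal O)=0$. So for every $d\ge1$, the Serre construction gives a bundle
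$$0\to\mathcal O\to E\to\mathcal I\to0,$$
where $\mathcal I=(z_1,z_2^d)$ at one point and is trivial elsewhere. Modulo codimension two, $E$ is a non-split extension of two simple objects of rank one. Its weight filtration therefore has labels $\mp\frac12$. The true exponents are $\mp\frac{d+1}2$, which are unbounded even in rank two.

Solutions of (1.1) pull back to solutions on $\mathbb P^2\times X'$ with a product Kähler form. This gives counterexamples in all higher dimensions.

**Bubbling can change the filtration and create a $\log\log t$ term.** Let $X$ be the product of an elliptic curve and $\mathbb P^1$, and let $p\in X$. Let $E'$ be the Serre bundle extending the ideal sheaf $\mathfrak m_p$ by $\mathcal O$. Let $E''$ be the non-split extension of $\mathcal O$ by $\mathcal O$. Their pushout along $\mathcal O$ is a bundle
$$0\to\mathcal O\to E\to\mathcal O\oplus\mathfrak m_p\to0.$$
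Modulo codimension two, its iterated weight filtration is $\mathcal O\subset E$, with labels $-\frac23\log t$ and $\frac13\log t$.

In contrast, the filtration $\mathcal O\subset E''\subset E$ with labels $-1,0,1$ is admissible. We may discard a nilpotent massless subrepresentation of $\phi$, since this does not change the potential $f$. What remains is
$$G_2\longrightarrow G_1\longleftarrow\circ\longleftarrow G_3,$$
with one-dimensional spaces, nonzero arrows, and one massless vertex $\circ$. This pair is balanced, so §§4–5 apply to it.

Its graded system is a non-split extension of $G_2$, of mass $1$, by the stable representation $G_1\leftarrow\circ\leftarrow G_3$, of mass $2$. The next grading takes the values $\frac23$ and $-\frac13$ on these factors. The recursion then stops, as in the proof of Corollary 2. So the flow has three distinct rates:
$$\beta_1=-\log t-\tfrac13\log\log t,\qquad\beta_2=\tfrac23\log\log t,\qquad\beta_3=\log t-\tfrac13\log\log t.$$

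## References

- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [DW] G. Daskalopoulos, R. Wentworth, Convergence properties of the Yang–Mills flow on Kähler surfaces, *J. reine angew. Math.* 575 (2004).
- [D84] S. Donaldson, Instantons and geometric invariant theory, *Comm. Math. Phys.* 93 (1984).
- [D85] S. Donaldson, Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles, *Proc. London Math. Soc.* 50 (1985).
- [D87] S. Donaldson, Infinite determinants, stable bundles and curvature, *Duke Math. J.* 54 (1987).
- [DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.
- [HKKP1] F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, Semistability, modular lattices, and iterated logarithms, arXiv:1706.01073.
- [HKKP2] F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, Iterated logarithms and gradient flows, arXiv:1802.04123.
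- [IN] A. Ibáñez Núñez, Refined Harder–Narasimhan filtrations in moduli theory, arXiv:2311.18050.
- [J] A. Jacob, The Yang–Mills flow and the Atiyah–Bott formula on compact Kähler manifolds, arXiv:1109.1550.
- [K] A. King, Moduli of representations of finite dimensional algebras, *Quart. J. Math.* 45 (1994).
- [KN] G. Kempf, L. Ness, The length of vectors in representation spaces, *Lecture Notes in Math.* 732 (1979).
- [L] S. T. Lam, Semistability and asymptotics of geometric flows, arXiv:2606.09235.
- [Sch] G. Schwarz, The topology of algebraic quotients, in *Topological Methods in Algebraic Transformation Groups*, Birkhäuser, 1989.
- [Sib] B. Sibley, Asymptotics of the Yang–Mills flow for holomorphic vector bundles over Kähler manifolds: the canonical structure of the limit, arXiv:1206.5491.
- [Sim] C. Simpson, Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization, *J. Amer. Math. Soc.* 1 (1988).
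- [T] T. Tajakka, Uhlenbeck compactification as a Bridgeland moduli space, *Int. Math. Res. Not.* (2023).
- [UY] K. Uhlenbeck, S.-T. Yau, On the existence of Hermitian–Yang–Mills connections in stable vector bundles, *Comm. Pure Appl. Math.* 39 (1986).
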